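\documentclass[11pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pair}[2]{\langle #1,#2^{\vee}\rangle}
\newcommand{\sq}{^{\langle 2\rangle}}

\title{On root data of affine supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Chevalley--Demazure classification of reductive groups to supergroups of basic type over an arbitrary commutative ring. We introduce super root data, and prove that every such datum comes from a split basic supergroup, which it determines up to isomorphism. The construction is uniform and does not start from a complex Lie superalgebra. We then list the irreducible root systems that occur, and determine exactly the rings over which each of them exists. As applications we obtain a rigidity theorem, and show that the exceptional basic supergroups of characteristic $p=2,3,5$ do not lift modulo $p^2$.
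\end{abstract}

\maketitle

\noindent
{\sc Key Words:} affine supergroup, root datum, Harish-Chandra pair, odd reflection

\medskip
\noindent
{\sc Mathematics Subject Classification (2020):} 14L15, 14M30, 17B22, 17B50

\section{Introduction}

\subsection{Basic definitions}\label{subsec:def}
Throughout, $\Bbbk$ is a non-zero commutative ring. Our conventions on super-objects are those of Masuoka and Shibata \cite{MS2}; in particular, odd elements of a super-commutative superalgebra square to zero. An affine supergroup $\bG$ with Hopf superalgebra $\mathbf{O}$ has an even part $\bG_{ev}$ and a Lie superalgebra $\g=\g_0\oplus\g_1$. Here $\g_1$ is dual to $\mathbf{O}_1/\mathbf{O}_0^+\mathbf{O}_1$. We call $\bG$ \emph{quasi-reductive} (cf.\ \cite{S2}) if this last module is finitely generated projective and $\bG_{ev}$ is smooth with connected reductive geometric fibres.

Let $\bG$ be quasi-reductive over an algebraically closed field, and let $T\subset\bG_{ev}$ be a maximal torus with character group $X$. Weight and parity grade $\g$ by $X\times\Z_2$. The non-zero degrees that occur are the \emph{roots}. We call $\bG$ \emph{basic} if every odd root $\gamma$ satisfies the following.
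\begin{itemize}
\item[(A1)] The weight of $\gamma$ is non-zero, $\dim\g_\gamma=1$, and $[\g_\gamma,\g_{-\gamma}]\ne0$.
\item[(A2)] $[\g_\beta,\g_\gamma]\neq0$ whenever $\beta$ and $\beta+\gamma$ are roots.
\item[(A3)] $\gamma+\alpha$ is a root whenever $\alpha$ is an even root with $\pair{\gamma}{\alpha}<0$.
\end{itemize}
These are familiar properties of the roots of a complex reductive group, imposed here on the odd roots only.

Over $\Bbbk$, a quasi-reductive supergroup is \emph{basic} if its geometric fibres are. It is \emph{split} if $\bG_{ev}$ is given a splitting \cite[XXII, 1.13]{SGA3}, with maximal torus $T$, such that the weight spaces of $\g_1$ are free. All reductive groups and all $\mathrm{GL}(m|n)$ are basic. So are the connected orthosymplectic supergroups when $2$ is a unit.

\subsection{Reductive groups and Chevalley supergroups}
By the work of Chevalley and Demazure \cite{SGA3}, split reductive groups over any ring are classified by root data. It is natural to ask for a super analogue.

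Fioresi and Gavarini \cite{FG1, G1} constructed integral forms of the supergroups attached to the complex simple Lie superalgebras of classical type \cite{K}. These were constructed again in \cite{MS1} by means of Harish-Chandra pairs. A uniqueness theorem was proved in \cite{FG2} over fields of characteristic $\neq 2,3$, under the assumption that the Lie superalgebra is already the reduction of a Chevalley form.

All these results start in characteristic zero. They therefore do not reach the exceptional Lie superalgebras of small characteristic, found by Elduque and Cunha \cite{E1, E2, CE} and by Bouarroudj, Grozman and Leites \cite{BGL}. Nor do they say which supergroups exist over a given ring. In another direction, Zubkov \cite{Z} has described the supergroups over a field whose even part is $\mathrm{GL}_2$, $\mathrm{SL}_2$ or $\mathrm{PSL}_2$.

\subsection{Main results}
A \emph{super root datum} over $\Bbbk$ consists of an ordinary root datum, a set of odd roots, and a line in $\operatorname{Hom}(X,\Bbbk)$ for each isotropic odd root; see Definition \ref{def:datum}. The lines take the place of coroots. They need not be spanned by cocharacters, so the notion depends on $\Bbbk$.

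\begin{theorem}\label{thm:main}
Over any non-zero commutative ring $\Bbbk$ we have the following.
\begin{itemize}
\item[(1)] Every basic supergroup is split \'etale locally, and every split one has a super root datum.
\item[(2)] Every super root datum is that of a split basic supergroup.
\item[(3)] Every isomorphism between the super root data of two split basic supergroups is induced by an isomorphism of the supergroups. The latter is unique if it is required to preserve pinnings.
\end{itemize}
\end{theorem}

Section \ref{sec:data} studies super root data, and Section \ref{sec:prelim} proves Part 1. Section \ref{sec:Lie} constructs a Lie superalgebra from the axioms. Parts 2 and 3 are proved in Section \ref{sec:main}.

In Section \ref{sec:list} we list the irreducible root systems, each with a necessary and sufficient condition on $\Bbbk$ for its existence; see Theorem \ref{thm:list}. For example, there is a split basic supergroup with even part $\mathrm{Spin}_{11}$ and odd part the spin module precisely when $5=0$ in $\Bbbk$. The applications to rigidity and lifting are Corollaries \ref{cor:rigid} and \ref{cor:lift}.

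\subsection{Comparison with earlier work}
Our main axiom (B4) is modelled on Serganova's generalized root systems \cite{S1}. Section \ref{sec:Lie} adapts to rings Kac's contragredient construction \cite{K} and the method of odd reflections and Weyl groupoids \cite{S1, HY, GHS}. The term ``root datum'' has a different meaning in \cite{GHS}. We also use the classical device of constructing a map through its graph \cite[14.2]{Hu}. The passage to supergroups rests on the equivalence of \cite{G2, MS2}.

The Lie superalgebras which our list gives over algebraically closed fields are known, up to toral parts, from \cite{K, BGL}. Those classifications are not used here. What is new is Theorem \ref{thm:main} and the determination of the base rings.

The theory does not cover all quasi-reductive supergroups. Condition (A1) excludes $\mathrm{P}(n)$, $\mathrm{Q}(n)$ and $\mathrm{PSL}(2|2)$. Degenerate fibres at bad primes, such as $F(4)$ in characteristic $3$, are not basic either.

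\section{Super root data}\label{sec:data}

\subsection{The axioms}
Let $(X,\Phi_0,X^\vee,\Phi_0^\vee)$ be a reduced root datum with Weyl group $W$. Set
\[
\Gamma=X\times\Z_2,\qquad \ft=\operatorname{Hom}(X,\Bbbk),
\]
and regard $\Phi_0$ as a subset of $X\times\{0\}$. An element $\beta\in\Gamma$ has a parity $|\beta|$, and it pairs with $X^\vee$ and with $\ft$ through its weight.

Let $\Phi_1\subset(X\setminus\{0\})\times\{1\}$ be a finite set. The elements of $\Phi=\Phi_0\cup\Phi_1$ are called roots. An odd root $\gamma$ is \emph{isotropic} if $2\gamma\notin\Phi_0$. All other roots, even or odd, are \emph{anisotropic}. For an anisotropic odd root $\delta$ put $\delta^\vee=2(2\delta)^\vee$. Thus every anisotropic root $\alpha$ gives a reflection $s_\alpha\beta=\beta-\pair{\beta}{\alpha}\alpha$ in $W$. A component of $\Phi_0$ containing such a $2\delta$ is of type $C_n$, $n\geq1$, since $2\delta$ pairs evenly with all coroots.

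For anisotropic $\alpha$ put $L_\alpha=\Bbbk\alpha^\vee\subset\ft$. Suppose that for each isotropic $\gamma$ we are given a direct summand $L_\gamma\subset\ft$ which is free of rank one. We write $h_\beta$ for a generator of $L_\beta$.

\begin{definition}\label{def:datum}
These data form a \emph{super root datum} over $\Bbbk$ if the following hold.
\begin{itemize}
\item[(B1)] $\Phi_1$ is stable under $W$ and $-1$, and $L_{\pm w\gamma}=wL_\gamma$ for $w\in W$.
\item[(B2)] If $\alpha$ is anisotropic, $\beta\in\Phi$ and $\pair{\beta}{\alpha}<0$, then $\beta+\alpha\in\Phi\cup\{0\}$.
\item[(B3)] $|\pair{\gamma}{\alpha}|!$ is a unit for all $\gamma\in\Phi_1$, $\alpha\in\Phi_0$. If there is an anisotropic odd root, then $2$ is a unit.
\item[(B4)] Let $\gamma$ be isotropic and $\beta\in\Phi$. Either exactly one of $\beta\pm\gamma$ is a root and $\beta(h_\gamma)$ is a unit, or neither is a root and $\beta(h_\gamma)=0$.
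\item[(B5)] If $\gamma$ is isotropic and $\beta,\beta+\gamma\in\Phi$, then $L_{\beta+\gamma}$ is generated by $\beta(h_\gamma)h_\beta+\gamma(h_\beta)h_\gamma$.
\end{itemize}
An \emph{isomorphism} is an isomorphism of root data which preserves the odd roots and the lines $L_\gamma$.
\end{definition}

Note that (B4) gives $\gamma(h_\gamma)=0$.

Fix a super root datum. We call $\beta$ \emph{orthogonal} to an anisotropic root $\alpha$ if $\pair{\beta}{\alpha}=0$. Let $\Phi_0'$ be the union of the irreducible components of $\Phi_0$ which are not orthogonal to $\Phi_1$, and let $\Phi'=\Phi_0'\cup\Phi_1$. Since $\Phi_1$ is $W$-stable, each $\alpha\in\Phi_0'$ is non-orthogonal to some odd root. The roots outside $\Phi'$ are orthogonal to $\Phi'$. Hence three roots with sum zero lie either all inside or all outside $\Phi'$.

\begin{lemma}\label{lem:first}
We have the following.
\begin{itemize}
\item[(1)] Let $\gamma$ be isotropic and $\alpha$ anisotropic. If $\pair{\gamma}{\alpha}\neq0$, then $\alpha(h_\gamma)$ is a unit. Otherwise $\alpha(h_\gamma)=0$ and $\gamma\pm\alpha\notin\Phi$.
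\item[(2)] If $\alpha$ is anisotropic, then $\Phi\cap\Z\alpha\subset\{\pm\alpha,\pm2\alpha\}$.
\item[(3)] For $\beta\in\Phi'$, the module $L_\beta$ is a free direct summand of rank one.
\item[(4)] If the Dynkin diagram of $\Phi_0'$ has a $d$-fold bond, then $d!$ is a unit.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The first case follows from (B2) and (B4). In the second, $s_\alpha$ interchanges $\gamma+\alpha$ and $\gamma-\alpha$, so neither is a root by (B4).

(2) As $\Phi_0$ is reduced, only odd multiples of an odd $\alpha$ need attention. By (B2) it suffices to exclude $\gamma=3\alpha$. This root would be isotropic, and $3$ would be a unit by (B3). Then $\gamma(h_\gamma)=0$ gives $\alpha(h_\gamma)=0$, contrary to (1).

(3) Let $\beta$ be anisotropic. If $2$ is a unit, use $\beta(\beta^\vee)=2$. If not, then by (B3), $\beta$ is even and $\pair{\gamma}{\beta}=1$ for some odd $\gamma$.

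(4) Let $\alpha,\beta$ be simple roots of $\Phi_0'$ with $\pair{\beta}{\alpha}=-d\le-2$. Using $s_\alpha$ and $s_\beta$ we find an odd root $\gamma$ for which $\pair{\gamma}{\alpha}$ and $\pair{\gamma}{\beta}$ are non-negative and not both zero. If $\pair{\gamma}{\beta}>0$, apply (B3) to the coroot $\alpha^\vee+d\beta^\vee$. If $\gamma$ is anisotropic, then $d=2$ and (B3) applies again. Otherwise $\beta(h_\gamma)=0$, while $\gamma$ is not orthogonal to the roots $\beta+t\alpha$, $1\le t\le d$. By (1), each $t\alpha(h_\gamma)$ is then a unit.
\end{proof}

\subsection{Strings}
Let $\alpha,\theta\in\Phi'$ with $\theta\notin\{\pm\alpha,\pm2\alpha\}$. The $\alpha$-\emph{string} through $\theta$ is the maximal sequence of roots
\[
\beta,\ \beta+\alpha,\ \dots,\ \beta+m\alpha
\]
which contains $\theta$. We call $m$ its \emph{length}. Given $h\in\ft$, define scalars $c_n$ by
\begin{equation}\label{eq:c}
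c_0=0,\qquad c_{n+1}=(\beta+n\alpha)(h)+(-1)^{|\alpha|}c_n .
\end{equation}

\begin{lemma}\label{lem:string}
For such a string, with $h=h_\alpha$, we have the following.
\begin{itemize}
\item[(1)] No member is $\pm\alpha$ or $\pm2\alpha$. If $\alpha$ is isotropic, then $m\le1$. If $\alpha$ is anisotropic, the string contains all roots in $\beta+\Z\alpha$, and $m=-\pair{\beta}{\alpha}$. In that case $m$ is even for odd $\alpha$, and $m!$ is a unit for even $\alpha$.
\item[(2)] $c_1,\dots,c_m$ are units, and $c_{m+1}=0$.
\item[(3)] If $m\geq1$, then $L_{\beta+m\alpha}$ is generated by $\beta(h_\alpha)h_\beta+m\,\alpha(h_\beta)h_\alpha$.
\item[(4)] An isotropic member is the first or the last. Moreover, $m\le4$.
\end{itemize}
\end{lemma}

\begin{proof}
For isotropic $\alpha$, Parts 1--3 follow from (B4) and (B5). Let $\alpha$ be anisotropic.

(1) Lemma \ref{lem:first} (2) shows $\beta\notin\Z\alpha$. The set $\Phi\cap(\beta+\Z\alpha)$ is $s_\alpha$-stable, and has no gaps by (B2). The claim on $m!$ follows from (B3) if $\beta$ is odd, and from Lemma \ref{lem:first} (4) if $\beta$ is even.

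(2) We may rescale $h$ by a unit. For even $\alpha$ and $h=\alpha^\vee$ we get $c_n=n(n-1-m)$. For odd $\alpha$, $m=2r$ and $h=(2\alpha)^\vee$ we get $c_{2t}=t$ and $c_{2t+1}=t-r$. Here $r!$ is a unit, since the $2\alpha$-string through $\beta$ has length $r$.

(3) For $h_\alpha=\alpha^\vee$ the element is $-m\,s_\alpha h_\beta$, and $m$ is a unit.

(4) The first claim is (B4). If $m\geq2$, then $\alpha$ and $\theta=\beta+\alpha$ are therefore anisotropic. Their weights are not proportional, by Lemma \ref{lem:first} (2). Hence $|\pair{\theta}{\alpha}|\le2$, unless both lie in a component of type $G_2$, in which case $m\le3$. Since $\pair{\theta}{\alpha}=2-m$, we get $m\le4$.
\end{proof}

\subsection{Reflections}
A family $(\beta_j)$ in $\Phi'$ is \emph{admissible} if for all $i\neq j$ we have $\beta_j-\beta_i\notin\Phi$ and $\beta_j\notin\{\pm\beta_i,\pm2\beta_i\}$. Fix $i$. Each $\beta_j$ with $j\neq i$ is then the first member of a $\beta_i$-string, say of length $m_j$. The \emph{reflected family} is
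\[
\beta_i'=-\beta_i,\qquad \beta_j'=\beta_j+m_j\beta_i\quad(j\ne i).
\]
We do not assume linear independence, which fails for the simple roots of $\mathrm{SL}(n|n)$.

\begin{lemma}\label{lem:reflect}
The reflected family is admissible.
\end{lemma}

\begin{proof}
If $\beta_i$ is anisotropic, the new family is the image of the old one under $s_{\beta_i}$. Let $\gamma=\beta_i$ be isotropic. Pairs involving $-\gamma$ satisfy the conditions, by Lemma \ref{lem:string} (1) and because $\gamma$ is odd. Let $\beta,\theta$ be two other members, at least one of which moves.

Suppose that both move. Then $\beta'-\theta'=\beta-\theta$ is neither a root nor zero, so $\beta'\neq\theta',2\theta'$. Note that $\gamma-\theta'$ and $\gamma-\beta'$ are roots. If $\beta'$ were $-\theta'$ or $-2\theta'$, then $\gamma+\theta'$ would be a root as well; in the second case use Lemma \ref{lem:string} (1). This contradicts (B4).

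Suppose that only $\beta$ moves. Then $\beta'(h_\gamma)$ is a unit and $\theta(h_\gamma)=0$. With (B3), this shows that neither of $\beta',\theta$ is $\pm1$ or $\pm2$ times the other. Assume that $\beta'-\theta$ is a root. Then the following holds for $\xi=\beta$:
\begin{equation}\label{eq:stair}
\xi,\ \xi+\gamma,\ \xi+\gamma-\theta\in\Phi,\qquad \xi-\theta\notin\Phi .
\end{equation}
Let $\xi\in\beta+\Z\gamma+\Z\theta$ satisfy \eqref{eq:stair}, and put $\eta=\xi+\gamma-\theta$. Since $\eta(h_\gamma)$ is a unit and $\eta-\gamma\notin\Phi$, we have $\eta+\gamma\in\Phi$. On the other hand, $\eta+\gamma+\theta=\xi+2\gamma\notin\Phi\cup\{0\}$.

If $\theta$ is anisotropic, take $\xi=\beta$. We have $\pair{\gamma}{\theta}=0$ and $\pair{\beta}{\theta}\le0$, whence $\pair{\eta+\gamma}{\theta}<0$. This contradicts (B2).

If $\theta$ is isotropic, then $\gamma(h_\theta)=0$ and $\beta'(h_\theta)$ is a unit. So $h_\theta$ takes a unit value on all of $\beta+\Z\gamma+\Z\theta$. By (B4), $\eta+\gamma-\theta\in\Phi$. Also $\eta-\theta\notin\Phi$, since $\eta+\theta\in\Phi$. Thus $\eta$ again satisfies \eqref{eq:stair}. We obtain infinitely many roots $\beta+n(\gamma-\theta)$, which is absurd.
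\end{proof}

\section{Basic results on supergroups}\label{sec:prelim}

\subsection{Harish-Chandra pairs}
Lie superalgebras are required to satisfy $[u,u]=0$ for even $u$, and $[[v,v],v]=0$ for odd $v$. A $2$-\emph{operation} is a quadratic map $\g_1\to\g_0$, $v\mapsto v\sq$, whose polarization is the bracket and which satisfies $\ad(v\sq)=(\ad v)^2$. We use the following case of \cite[Theorems 5.4 and 5.7]{MS2}; the first of these is due to Gavarini \cite{G2}.

\begin{theorem}\label{thm:HC}
The functor $\bG\mapsto(\bG_{ev},\Lie(\bG))$ is an equivalence from the category of quasi-reductive supergroups with $\g_1$ free to the category of the following pairs $(G,\g)$:
\begin{itemize}
\item $G$ is a reductive group, and $\g=\Lie(G)\oplus V$ is a Lie superalgebra with a $2$-operation;
\item $V$ is a $G$-module, free of finite rank, and the derived action of $\Lie(G)$ on $V$ is the bracket;
\item the bracket and the $2$-operation on $V$ are $G$-equivariant.
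\end{itemize}
\end{theorem}

Let $G$ be split reductive, with root vectors $X_\alpha$ and root subgroups $x_\alpha(t)$. These subgroups and $T$ generate $G$ as an fppf sheaf, so stability and equivariance can be tested on them. On any $G$-module we have $x_\alpha(t)=\sum_a t^aX_\alpha^{(a)}$, where $X_\alpha^{(a)}$ has weight $a\alpha$ and $a!\,X_\alpha^{(a)}=X_\alpha^a$; see \cite[II.1.19]{J}.

Given a super root datum, let $N\geq 0$ be the least upper bound of the numbers $|\pair{\gamma}{\alpha}|$, $\gamma\in\Phi_1$, $\alpha\in\Phi_0$. On a module whose weights lie in the convex hull of those of $\Phi_1$, we have $X_\alpha^{(a)}=0$ for $a>N$. By (B3) it follows that
\begin{equation}\label{eq:exp}
x_\alpha(t)=\sum_{a=0}^N \frac{t^a}{a!}X_\alpha^a\quad(\alpha\in\Phi_0'),\qquad x_\alpha(t)=1\quad(\alpha\notin\Phi_0').
\end{equation}

\subsection{A formula in rank one}
Consider a graded Lie superalgebra whose component of degree zero is $\ft$, acting on each component through its degree. Let $e,f$ have degrees $\alpha,-\alpha$, and put $h=[f,e]$. If $\alpha$ is odd, the Jacobi identity gives
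\begin{equation}\label{eq:osp}
[f,[e,e]]=2\alpha(h)e,\qquad [[f,f],[e,e]]=4\alpha(h)h .
\end{equation}

\begin{lemma}\label{lem:rankone}
Let $x_0,y_0$ have degrees $\beta,-\beta$, with $[f,x_0]=0=[e,y_0]$. Put $x_n=(\ad e)^nx_0$, $y_n=(\ad f)^ny_0$, $h'=[y_0,x_0]$ and $\epsilon=(-1)^{|\alpha|}$. With $c_n$ as in \eqref{eq:c}, we have for $n\geq1$
\begin{gather*}
[f,x_n]=c_nx_{n-1},\qquad [e,y_n]=\epsilon c_ny_{n-1},\\
[y_n,x_n]=\pm c_2\cdots c_n\big(\beta(h)h'+n\,\alpha(h')h\big).
\end{gather*}
\end{lemma}

\begin{proof}
The first two formulas follow by induction. Put $z_n=[y_n,x_n]$, $w_n=[y_{n-1},x_n]$, $w_0=0$ and $\sigma_n=(-1)^{|\alpha||y_n|}$. Applying $\ad e$ to $z_n$ and $\ad f$ to $w_{n+1}$, we get
\[
\sigma_nw_{n+1}=-\alpha(z_n)e-\epsilon c_nw_n,\qquad z_{n+1}=[f,w_{n+1}]-\sigma_nc_{n+1}z_n .
\]
Set $u_1=-\sigma_0$ and $u_{n+1}=-\sigma_nc_{n+1}u_n$. Induction and \eqref{eq:c} now give $w_n=u_n\alpha(h')e$ and $z_n=u_n(c_1h'+n\alpha(h')h)$.
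\end{proof}

\subsection{The root datum of a basic supergroup}
Reductive groups are split \'etale locally \cite[XXII, 2.3]{SGA3}, and the weight spaces of $\g_1$ are locally free. So basic supergroups are split \'etale locally. The next result completes the proof of Theorem \ref{thm:main} (1).

\begin{prop}\label{prop:datum}
Let $\bG$ be split basic. Its roots, with $L_\gamma=[\g_\gamma,\g_{-\gamma}]$ for isotropic $\gamma$, form a super root datum. We have $[\g_\beta,\g_{-\beta}]=L_\beta$ for all roots $\beta$, and
\begin{equation}\label{eq:onto}
[\g_\beta,\g_\gamma]=\g_{\beta+\gamma}\qquad(\gamma\in\Phi_1;\ \beta,\ \beta+\gamma\in\Phi).
\end{equation}
\end{prop}

\begin{proof}
The root spaces are free of rank one. Since (A1) and (A2) hold on all fibres, we get \eqref{eq:onto}, and $[\g_\gamma,\g_{-\gamma}]$ is a free direct summand of rank one for odd $\gamma$. Axiom (B1) holds because $W$ is represented in $\bG_{ev}(\Bbbk)$. For even $\alpha$, Axiom (B2) follows from (A3).

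Apply Lemma \ref{lem:rankone} to an $\alpha$-string of odd roots, of length $m$, where $\alpha$ is even. By \eqref{eq:onto} the scalars $n(n-1-m)$, $1\le n\le m$, are units. So $m!$ is a unit. If $\delta$ is odd anisotropic and $v$ generates $\g_\delta$, then $[v,v]=2v\sq$ generates $\g_{2\delta}$, so $2$ is a unit. This proves (B3). Moreover, \eqref{eq:osp} and \eqref{eq:onto} show $[\g_\delta,\g_{-\delta}]=\Bbbk\delta^\vee$.

Let $\gamma$ be isotropic and let $v$ generate $\g_\gamma$. Then $v\sq\in\g_{2\gamma}=0$, so $(\ad v)^2=0$. Applied to $\g_{-\gamma}$ this gives $\gamma(h_\gamma)=0$. By \eqref{eq:onto} it also shows that $\beta\pm\gamma$ are never both roots. Let $\beta\neq\pm\gamma$ be a root. Replacing $\gamma$ by $-\gamma$ if necessary, assume $\beta-\gamma\notin\Phi$. Lemma \ref{lem:rankone} with $n=1$, together with \eqref{eq:onto}, gives (B4) and (B5).

It remains to prove (B2) for an odd anisotropic root $\delta$. Let $\beta_0$ be the root in $\beta+\Z\delta$ for which $\pair{\beta_0}{\delta}=-2r$ is least. Then $r>0$ and $\beta_0\neq\pm\delta$. The integer $r=-\pair{\beta_0}{(2\delta)}$ is a unit by (B3); note that $r\le2$ if $\beta_0$ is even. So $c_1$ is a unit in Lemma \ref{lem:rankone}, and $\beta_0+\delta$ is a root. Now apply $s_\delta$ and (B2) for $2\delta$, starting from $\beta_0$ and $\beta_0+\delta$. This gives $\beta_0+n\delta\in\Phi\cup\{0\}$ for $0\le n\le2r$, as required.
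\end{proof}

\section{Construction of Lie superalgebras}\label{sec:Lie}

\subsection{Models}
Fix a super root datum and a linear form $\ell:X\to\Z$ which vanishes on no root. Call a root $\beta$ positive if $\ell(\beta)>0$. For $\Psi\subset\Phi$, let $\Pi(\Psi)$ be the set of positive roots in $\Psi$ which are not sums of two positive roots in $\Psi$. The family $\Pi(\Phi')$ is admissible.

Let $\Psi$ be $\Phi'$ or $\Phi_0'$. A \emph{model} for $\Psi$ is a $\Gamma$-graded Lie superalgebra $\fa=\ft\oplus\bigoplus_{\beta\in\Psi}\fa_\beta$ such that $\ft$ acts through the degrees, each $\fa_\beta$ is free of rank one, and
\[
[\fa_\beta,\fa_{-\beta}]=L_\beta,\qquad [\fa_\alpha,\fa_\beta]=\fa_{\alpha+\beta}\quad\text{if }\alpha,\ \beta,\ \alpha+\beta\in\Psi .
\]

\begin{lemma}\label{lem:unique}
Let $\fa,\tilde\fa$ be models for $\Psi$. For $\pi\in\Pi(\Psi)$ choose generators $e_\pi\in\fa_\pi$ and $\tilde e_\pi\in\tilde\fa_\pi$. There is a unique graded isomorphism $\fa\to\tilde\fa$ which is the identity on $\ft$ and sends $e_\pi$ to $\tilde e_\pi$.
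\end{lemma}

\begin{proof}
There are unique $f_\pi,\tilde f_\pi$ of degree $-\pi$ with $[f_\pi,e_\pi]=h_\pi=[\tilde f_\pi,\tilde e_\pi]$. By induction on $|\ell|$, the algebra $\fa$ is generated by $\ft$ and the $e_\pi,f_\pi$, and similarly for $\tilde\fa$. This proves uniqueness.

Let $D\subset\fa\times\tilde\fa$ be generated by the diagonal of $\ft$ and the pairs $(e_\pi,\tilde e_\pi)$, $(f_\pi,\tilde f_\pi)$. It maps onto both factors. Differences of elements of $\Pi(\Psi)$ are not in $\Psi$, so the usual triangular decomposition shows that the component of $D$ of degree zero is the diagonal. If $(x,0)\in D$ has degree $\beta\in\Psi$, then $[x,\fa_{-\beta}]=0$, and hence $x=0$ by Lemma \ref{lem:first} (3). The same holds for $(0,x)$. So $D$ is the graph of an isomorphism.
\end{proof}

\subsection{Existence of a model}

\begin{prop}\label{prop:model}
There exists a model for $\Phi'$.
\end{prop}

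The proof takes the rest of this section. Put $\Pi=\Pi(\Phi')$. Let $Q$ be the free abelian group on $\Pi$, and let $\nu\mapsto\bar\nu$ be the natural map $Q\to\Gamma$. Through this map, elements of $Q$ have parities and pair with $\ft$.

\subsubsection{Step 1}
Let $F$ be the free associative algebra on symbols $t_\pi$ of degree $\pi\in Q$. On $F\otimes\operatorname{Sym}(\ft)$ define operators as follows. Let $e_\pi$ be left multiplication by $t_\pi$. Let $H\in\ft$ act in degree $\nu$ as multiplication by $\bar\nu(H)+H$. Let $f_\pi$ vanish in degree zero and satisfy
\[
f_\pi(t_\rho z)=\delta_{\pi\rho}\,h_\pi(z)+(-1)^{|\pi||\rho|}\,t_\rho f_\pi(z).
\]
These operators generate a $Q$-graded Lie superalgebra in which $[f_\pi,e_\rho]=\delta_{\pi\rho}h_\pi$. Its component of degree zero is $\ft$, acting through the degrees. Let $\fa$ be its quotient by the largest graded ideal meeting $\ft$ trivially. Put $\Delta=\{\nu\neq0\mid\fa_\nu\neq0\}$.

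A \emph{frame} is a basis $B$ of $Q$, with elements $e_b\in\fa_b$ and $f_b\in\fa_{-b}$ for $b\in B$, such that
\begin{itemize}
\item the family $(\bar b)_{b\in B}$ is admissible;
\item $\fa$ is generated by $\ft$ and the $e_b,f_b$;
\item $[f_b,e_b]$ generates $L_{\bar b}$, and $[f_b,e_c]=0$ for $b\neq c$.
\end{itemize}
Thus $\Pi$ is a frame. For any frame, $\fa$ is the sum of $\ft$, the subalgebra generated by the $e_b$, and the subalgebra generated by the $f_b$. In particular $\Delta\subset\N B\cup-\N B$.

An element of non-zero degree in $\N B$ which is killed by all $\ad f_b$ generates an ideal meeting $\ft$ trivially. Such an element is therefore zero. We refer to this, and to its counterpart for $-\N B$, as \emph{minimality}.

The spaces $\fa_{\pm b}$ are free of rank one, and $\fa_{nb}=0$ for $|n|\geq3$. If $\bar b$ is even, then $\fa_{\pm2b}=0$. The same holds for isotropic $\bar b$, by \eqref{eq:osp} and minimality. If $\bar b$ is odd anisotropic, then \eqref{eq:osp} shows that $\fa_{\pm2b}$ are free of rank one, with bracket $L_{2\bar b}$.

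\subsubsection{Step 2}
We show that a frame can be reflected at any $b\in B$. Put $\alpha=\bar b$, $e=e_b$ and $f=f_b$. For $c\neq b$ put $\beta=\bar c$, and let $m=m_c$ be the length of the $\alpha$-string beginning with $\beta$. Use the notation of Lemma \ref{lem:rankone} with $x_0=e_c$ and $y_0=f_c$.

We claim $x_{m+1}=0$. This element is killed by $\ad f$, by Lemma \ref{lem:string} (2), and by $\ad f_d$ for $d\neq b,c$. Further,
\[
[f_c,x_{m+1}]=\pm\alpha(h')(\ad e)^me .
\]
If $m=0$, the $\beta$-string through $\alpha$ also has length zero, so $\alpha(h')=0$. If $m=1$, then $\alpha$ is even or isotropic, so $[e,e]=0$. If $m\geq2$, then $(\ad e)^me=0$. The claim follows by minimality. In the same way $y_{m+1}=0$.

Let $B'$ consist of $-b$, with elements $(f,e)$, and of the $c+m_cb$, with elements $(x_m,y_m)$. It is admissible by Lemma \ref{lem:reflect}. The new elements and $\ft$ generate $\fa$, since $c_1,\dots,c_m$ are units. By Lemmas \ref{lem:rankone} and \ref{lem:string} (3), $[y_m,x_m]$ generates $L_{\beta+m\alpha}$. The mixed brackets involving $e$ or $f$ vanish by the claim. The other mixed brackets vanish because their degrees lie outside $\N B\cup-\N B$. So $B'$ is a frame.

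The set $\Delta\cap\N B'$ is obtained from $\Delta\cap\N B$ by replacing $b$, and $2b$ if present, by their negatives. Start with $\Pi$, and reflect at a member of $B\cap\N\Pi$ as long as there is one. No element is used twice, and all those used lie in the finite set $\{\nu\in\N\Pi\mid\bar\nu\in\Phi\}$. So the process stops, at a frame contained in $-\N\Pi$. At that point every element of $\Delta$ has changed sides.

Hence every $\nu\in\Delta$ is $\pm b$ or $\pm2b$ for a member $b$ of some frame. By Step 1, $\Delta=-\Delta$, and for all $\nu\in\Delta$,
\begin{equation}\label{eq:Delta}
\bar\nu\in\Phi',\qquad \fa_\nu\ \text{is free of rank one},\qquad [\fa_\nu,\fa_{-\nu}]=L_{\bar\nu}.
\end{equation}

\subsubsection{Step 3}
We prove that $\Delta\to\Phi'$ is bijective. The main tool is the following.
\begin{itemize}
\item[($*$)] Let $\mu,\nu\in\Delta$, and suppose that $\bar\nu$ begins a $\bar\mu$-string of length $m$. Then $\nu+n\mu\in\Delta$ and $[\fa_\mu,\fa_{\nu+(n-1)\mu}]=\fa_{\nu+n\mu}$ for $1\le n\le m$.
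\end{itemize}
Indeed, $\fa_{\nu-\mu}=0$ by \eqref{eq:Delta}, so Lemmas \ref{lem:rankone} and \ref{lem:string} (2) apply.

\emph{Injectivity.} Suppose that $\mu\neq\mu'$ in $\Delta$ have the same image $\beta$, with $\ell(\beta)>0$ minimal. Then $\fa_{\mu'-\mu}=0$.

Assume first that $\beta$ is anisotropic. Apply Lemma \ref{lem:rankone} with $e\in\fa_\mu$, $h=\beta^\vee$ and $x_0$ generating $\fa_{\mu'}$. If $\beta$ is odd, then $c_1=c_2=2$ is a unit. So $x_2\neq0$ and $3\beta$ is a root, which is impossible. If $\beta$ is even, then $x_1=0$, so $2=c_1=0$ in $\Bbbk$.

Thus $\beta$ is isotropic, or $2=0$ and all strings have length at most one. In both cases $\beta$ is an end of every string through it, and it is not twice a root.

One of $\mu,\mu'$, say $\mu$, is not in $\Pi$. So $\mu=\nu+\nu'$ with $\nu,\nu'\in\Delta\cap\N\Pi$. Now $\beta$ begins a $(-\bar\nu')$-string of positive length, and ($*$) gives $\mu'-\nu'\in\Delta$. This element has the same image as $\nu$, so it equals $\nu$ by the choice of $\beta$. Hence $\mu'=\mu$, a contradiction.

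\emph{Surjectivity.} Let $\beta\in\Phi'$ lie outside the image, with $\ell(\beta)>0$ minimal. Then $\beta=\theta+\alpha$, with positive roots $\theta,\alpha$ in the image and $\ell(\alpha)\le\ell(\beta)/2$. By Steps 1 and 2, $\beta\neq2\alpha$.

Let $\beta-a\alpha$ be the first member of the $\alpha$-string through $\beta$. Then $1\le a\le4$ by Lemma \ref{lem:string} (4). If $a\geq2$, then $\ell(\alpha)<\ell(\beta)/2$, because $\ell$ does not vanish on the root $\beta-2\alpha$. In all cases $|\ell(\beta-a\alpha)|<\ell(\beta)$. So $\beta-a\alpha$ is in the image, and then so is $\beta$ by ($*$). This is a contradiction.

We may now regard $\fa$ as $\Gamma$-graded. The equality $[\fa_\alpha,\fa_\beta]=\fa_{\alpha+\beta}$ follows from ($*$) if $\beta\notin\{\pm\alpha,\pm2\alpha\}$, and from Step 1 and \eqref{eq:osp} otherwise. Together with \eqref{eq:Delta}, this proves Proposition \ref{prop:model}. \qed

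\section{The existence and isomorphism theorems}\label{sec:main}

Fix a super root datum, and let $G$ be the split reductive group with the underlying root datum \cite[XXV, 1.1]{SGA3}. Put
\[
\g_0'=\ft\oplus\bigoplus_{\alpha\in\Phi_0'}\Bbbk X_\alpha\subset\Lie(G).
\]
The Chevalley structure constants along a string of length $m$ are $\pm1,\dots,\pm m$. They are units by Lemma \ref{lem:string} (1). Hence $\g_0'$ is a model for $\Phi_0'$.

\subsection{Existence}
We prove Theorem \ref{thm:main} (2) by constructing a pair as in Theorem \ref{thm:HC}. Let $\fa$ be a model for $\Phi'$, and let $V$ be its odd part. Its even part is a model for $\Phi_0'$, which we identify with $\g_0'$ by Lemma \ref{lem:unique}.

\subsubsection{Step 1}
We make $V$ into a $G$-module. Join two odd roots if they differ by an even root, and let $C$ be a connected component of the resulting graph. Then $V_C=\bigoplus_{\gamma\in C}\fa_\gamma$ is a $\g_0'$-submodule. Any two of its root spaces are mapped isomorphically to each other by products of the $X_\alpha$.

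Choose $\lambda\in C$ with $\ell(\lambda)$ maximal, and a generator $v'$ of $\fa_\lambda$. Then $\lambda$ is dominant by (B2), and $v'$ is killed by the positive root vectors.

Let $V(\lambda)$ be the Weyl module over $\Bbbk$, with highest weight vector $v$. Formula \eqref{eq:exp} holds on it. So $v$ generates $V(\lambda)$ over $\g_0'$, and its graded $\g_0'$-submodules are $G$-submodules.

Let $D\subset V(\lambda)\oplus V_C$ be the $\g_0'$-submodule generated by $(v,v')$. Its component of weight $\lambda$ is $\Bbbk(v,v')$. The graded submodule $D\cap V_C$ therefore vanishes in weight $\lambda$, and so is zero. Thus $D$ is the graph of a graded $\g_0'$-linear surjection $V(\lambda)\to V_C$. This makes $V_C$, and hence $V$, into a $G$-module, whose derived action extends that of $\g_0'$.

\subsubsection{Step 2}
We show that the bracket $V\otimes V\to\Lie(G)$ is $G$-equivariant. It is $T$-equivariant. For $\alpha\notin\Phi_0'$, the element $x_\alpha(t)$ acts trivially on $V$. It also fixes $[V,V]$, since $\alpha(h_\gamma)=0$ for all odd $\gamma$.

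Let $\alpha\in\Phi_0'$, $u=x_\alpha(t)\in G(\Bbbk[t])$ and $\mathfrak l=\ft+\Bbbk X_\alpha+\Bbbk X_{-\alpha}$. Let $M,M'\subset V$ be the sums of the root spaces along two $\alpha$-strings, of lengths $m,m'$. Let $x$ generate the first root space of $M$, and let $y$ generate the last one of $M'$. Then $x\otimes y$ generates $M\otimes M'$ over $\mathfrak l$, as one sees by applying powers of $X_\alpha$ and then of $X_{-\alpha}$.

Let $\phi:M\otimes M'\to\Lie(G)$ be the bracket. Both $\phi$ and $u^{-1}\phi u$ are $\mathfrak l$-linear, since $u$ normalizes $\mathfrak l\otimes\Bbbk[t]$. It suffices to compare them on $x\otimes y$. With $z=[x,y]$ we have
\[
\phi(u(x\otimes y))=\sum_{a=0}^m\frac{t^a}{a!}X_\alpha^az,\qquad X_\alpha^{m+1}z=0 .
\]
So we must show $X_\alpha^{(a)}z=0$ for $a>m$. This is clear if $a!$ is a unit. Otherwise $a\geq2$, and all $\alpha$-strings have length less than $a$. Then $X_\alpha^{(a)}z$ can be non-zero only if $a=2$ and $z$ has degree $-\alpha$. But that degree forces $m=m'+2$, contrary to $a>m$.

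It follows that $\g=\Lie(G)\oplus V$ is a Lie superalgebra. Indeed, the identities with an even argument follow from equivariance, and those with only odd arguments hold in $\fa$.

\subsubsection{Step 3}
Choose generators $v_\gamma\in\fa_\gamma$ for $\gamma\in\Phi_1$, and an order on $\Phi_1$. Put $v_\gamma\sq=\frac12[v_\gamma,v_\gamma]$ for anisotropic $\gamma$, and $v_\gamma\sq=0$ for isotropic $\gamma$. In the latter case $[v_\gamma,v_\gamma]=0$, and (B4) gives $(\ad v_\gamma)^2=0$ on $\g$. Therefore
\[
\Big(\sum_\gamma a_\gamma v_\gamma\Big)\sq=\sum_\gamma a_\gamma^2v_\gamma\sq+\sum_{\gamma<\gamma'}a_\gamma a_{\gamma'}[v_\gamma,v_{\gamma'}]
\]
defines a $2$-operation.

If $2$ is a unit, this operation is $\frac12[v,v]$, and so is equivariant. If not, all odd roots are isotropic and $N\le1$. For a point $g$ of $G$, the quadratic map $(gv)\sq-g(v\sq)$ has zero polarization, so it suffices to evaluate it on the $v_\gamma$. It vanishes there for $g\in T$. For $g=x_\alpha(t)$ we get
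\[
(v_\gamma+t[X_\alpha,v_\gamma])\sq=-t(\ad v_\gamma)^2X_\alpha=0 .
\]

Theorem \ref{thm:HC} now gives a quasi-reductive supergroup with even part $G$ and Lie superalgebra $\g$. Since $\fa$ is a model, this supergroup is split basic and has the given super root datum. \qed

\subsection{Isomorphisms}
A \emph{pinning} of a split basic supergroup is a choice of $\ell$ and of generators $e_\pi\in\g_\pi$ for $\pi\in\Pi(\Phi)$. An isomorphism of super root data identifies the tori, so Theorem \ref{thm:main} (3) takes the following form.

\begin{theorem}\label{thm:iso}
Let $\bG,\tilde\bG$ be pinned basic supergroups with the same super root datum and the same $\ell$. There is a unique isomorphism $\bG\to\tilde\bG$ which is the identity on $T$ and sends $e_\pi$ to $\tilde e_\pi$ for all $\pi\in\Pi(\Phi)$.
\end{theorem}

\begin{proof}
The set $\Pi(\Phi)$ consists of $\Pi(\Phi')$ and the simple roots of $\Phi_0\setminus\Phi_0'$. By Proposition \ref{prop:datum} and the remark on $\g_0'$ above, $\g'=\ft\oplus\bigoplus_{\beta\in\Phi'}\g_\beta$ is a model for $\Phi'$. Lemma \ref{lem:unique} gives $\phi:\g'\to\tilde\g'$ with $\phi(e_\pi)=\tilde e_\pi$ for $\pi\in\Pi(\Phi')$.

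By the isomorphism theorem for pinned reductive groups \cite[XXIII, 4.1]{SGA3}, there is a unique $\psi:\bG_{ev}\to\tilde\bG_{ev}$ with the following properties. It is the identity on $T$, its differential agrees with $\phi$ on the simple root spaces of $\Phi_0'$, and it sends $e_\pi$ to $\tilde e_\pi$ for $\pi\notin\Phi'$. By Lemma \ref{lem:unique}, $d\psi=\phi$ on $\g_0'$.

Formula \eqref{eq:exp} shows that $\phi:\g_1\to\tilde\g_1$ is equivariant with respect to $\psi$. The $2$-operations correspond, because $v_\gamma\sq$ is necessarily $0$ for isotropic $\gamma$ and $\frac12[v_\gamma,v_\gamma]$ otherwise. Theorem \ref{thm:HC} gives the required isomorphism. Any such isomorphism induces $\phi$ and $\psi$, which proves uniqueness.
\end{proof}

In particular, the automorphisms of $\bG$ which are the identity on $T$ form the group $(\Bbbk^\times)^{\Pi(\Phi)}$.

\section{The classification over a commutative ring}\label{sec:list}

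\subsection{Components}
Let $\lambda$ be a dominant isotropic root. Let $\Phi(\lambda)$ consist of $\pm W\lambda$, the irreducible components of $\Phi_0$ not orthogonal to $\lambda$, and the odd roots $\delta$ with $2\delta$ in these components.

\begin{lemma}\label{lem:comp}
We have the following.
\begin{itemize}
\item[(1)] If $\gamma\notin\pm W\lambda$ is isotropic, then $\gamma(h_\lambda)=0$, and $\gamma$ is orthogonal to the even roots of $\Phi(\lambda)$.
\item[(2)] The odd roots of $\Phi(\lambda)$ are the weights of $V(\lambda)$ and their negatives.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Two isotropic roots which differ by a root $\alpha$ are interchanged by $s_\alpha$, by Lemma \ref{lem:string} (4). So $h_\lambda$ vanishes on $W\gamma$. Hence $\pair{w\gamma}{\alpha}\,\alpha(h_\lambda)=0$ for all $w\in W$ and $\alpha\in\Phi_0$. By (B3) and Lemma \ref{lem:first} (1), $W\gamma$ is orthogonal to every $\alpha$ which is not orthogonal to $\lambda$.

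(2) The weights $\mu$ of $V(\lambda)$ are odd roots, by (B2) and \cite[13.4, 21.3]{Hu}. They are orthogonal to the even roots outside $\Phi(\lambda)$, so the anisotropic ones lie in $\Phi(\lambda)$. An isotropic $\mu\neq\lambda$ differs from another weight by an even root of $\Phi(\lambda)$. By Lemma \ref{lem:first} (1) and Part 1, it lies in $\pm W\lambda$.

Conversely, an anisotropic odd $\delta\in\Phi(\lambda)$ is non-orthogonal to some $\gamma\in W\lambda$. So $\pm\delta=\gamma-\alpha$ for an even root $\alpha$. As $\gamma$ is an end of its $\alpha$-string, this root lies between $\gamma$ and $s_\alpha\gamma$.
\end{proof}

Thus $\Phi$ is partitioned into \emph{components}. These are the sets $\Phi(\lambda)$, and the remaining irreducible components of $\Phi_0$ together with their odd halves. If one of the latter has odd roots, it is of type $C_n$, with long roots $\pm2\delta_i$ and odd roots $\pm\delta_i$. We then put $\lambda=\delta_1$.

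A component with odd roots is of \emph{kind} II if $-\lambda\in W\lambda$, and of kind I otherwise. Its \emph{type} consists of its even root system, the restriction of $\lambda$ to the coroots, and its kind, up to isomorphism.

We number fundamental weights as in \cite{Bo}. We write $\varepsilon_1$ for the highest weight of the vector representation of $B_m$ or $D_m$. Here $B_1=C_1=A_1$, $D_2=A_1\times A_1$ and $D_3=A_3$, while $A_0$ and $B_0$ are empty. An $A_1$ written without a weight carries $\omega_1$.

\begin{theorem}\label{thm:list}
A type occurs in a super root datum over $\Bbbk$ if and only if it is in the table below and $\Bbbk$ satisfies the condition in its row. Except for the type $A_1\times A_1\times A_1$, the roots determine the values of $h_\lambda$ on $\Phi$ up to a common unit.
\end{theorem}

\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|p{2.6cm}|c|p{8cm}|}
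\hline
Condition on $\Bbbk$ & Kind & Even roots and $\lambda$\\ \hline
none & I & $(A_m,\omega_1)\times(A_n,\omega_1)$, \ $m,n\geq0$\\ \hline
$0$ is a sum of three units & II & $A_1\times A_1\times A_1$\\ \hline
$2$ is a unit & I & $(C_n,\omega_1)$, \ $n\geq2$\\
 & II & $(D_m,\varepsilon_1)\times(C_n,\omega_1)$, \ $m\geq2$, $n\geq1$, $m+n\geq4$\\
 & II & $(B_m,\varepsilon_1)\times(C_n,\omega_1)$, \ $m\geq0$, $n\geq1$\\ \hline
$6$ is a unit & II & $(B_3,\omega_3)\times A_1$; \ $(G_2,\omega_1)\times A_1$\\ \hline
$5=0$ & II & $(B_5,\omega_5)$; \ $(C_2,\omega_1+\omega_2)$\\ \hline
$3=0$ & I & $(B_3,\omega_3)$\\
 & II & $(A_5,\omega_3)$; $(D_6,\omega_6)$; $(E_7,\omega_7)$; $(B_6,\omega_6)$; $(C_3,\omega_3)$; $(C_4,\omega_3)$; $(B_4,\omega_4)\times A_1$; $(A_2,\omega_1+\omega_2)\times A_1$; $(C_3,\omega_2)\times A_1$; $(F_4,\omega_4)\times A_1$\\ \hline
$2=0$ & I & $(A_n,\omega_2)$, $n\geq3$; $(D_n,\varepsilon_1)$, $n\geq4$; $(D_5,\omega_5)$; $(E_6,\omega_1)$\\
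 & II & $(D_m,\varepsilon_1)\times(D_n,\varepsilon_1)$, $m,n\geq2$; $(A_7,\omega_4)$; $(D_8,\omega_8)$; $(A_5,\omega_3)\times A_1$; $(D_6,\omega_6)\times A_1$; $(E_7,\omega_7)\times A_1$\\ \hline
\end{tabular}
\end{center}

\medskip
The first four blocks are the root systems of $\mathfrak{gl}$, of $D(2,1;a)$, of $\mathfrak{osp}$, and of $F(4)$ and $G(3)$.

\subsection{Proof of Theorem \ref{thm:list}}
For a component without isotropic roots the axioms say only that $2$ is a unit. This is the entry $B_0\times C_n$. The first row is realized by $\mathrm{GL}(m+1|n+1)$.

Let $\lambda$ be isotropic and $h=h_\lambda$. By Lemmas \ref{lem:first} (1) and \ref{lem:comp} (1), $h$ vanishes on the other components. Since $\lambda(h)=0$, its values on $\Phi(\lambda)$ are determined by those on the simple roots of $\Phi_0$. The latter values are units or zero, according as the simple root is not or is orthogonal to $\lambda$.

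Call $\mu\in W\lambda$ \emph{near} if $\lambda-\mu$ is a root, and \emph{far} if $\lambda+\mu$ is a root. Far weights occur only in kind II, by the proof of Lemma \ref{lem:comp} (1). Axiom (B4) says that no $\mu$ is both, that $\mu(h)$ is a unit if $\mu$ is one of the two, and that $\mu(h)=0$ otherwise.

To construct root data we use a $W$-invariant symmetric bilinear form $b:X\times X\to\Bbbk$ such that $b(\alpha,-)$ generates $L_\alpha$ for every anisotropic $\alpha$. We put $h_\beta=b(\beta,-)$. Then the lines are $W$-equivariant, (B4) need only be checked for $\gamma=\lambda$, and (B5) follows from (B4).

\subsubsection{The minuscule case}
Suppose that $\lambda$ is minuscule on each of the $s$ irreducible even components of $\Phi(\lambda)$. The $i$-th component has one simple root $\alpha_i$ not orthogonal to $\lambda$; put $u_i=\alpha_i(h)$. The \emph{level} of $\mu\in W\lambda$ is $n=(n_1,\dots,n_s)$, where $n_i$ is the coefficient of $\alpha_i$ in $\lambda-\mu$. Thus $\mu(h)=-\sum n_iu_i$. Write $|n|=\sum n_i$, and let $e_i$ be the standard basis vectors.

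The levels fill a box $0\le n_i\le r_i$. From the tables in \cite{Bo}, $r_i$ is as follows.
\[
\begin{array}{ccccccc}
(A_n,\omega_j)&(D_n,\varepsilon_1)&(D_n,\omega_n)&E_6&E_7&(B_n,\omega_n)&(C_n,\omega_1)\\ \hline
\min(j,n+1-j)&2&\lfloor n/2\rfloor&2&3&n&2
\end{array}
\]
Here $n\geq3$ for $B_n$ and $D_n$, and $n\geq2$ for $C_n$. Put $d_i=2$ for $B_n$ and $C_n$, and $d_i=1$ otherwise.

The near weights are those of level $te_i$ with $1\le t\le d_i$. In particular $2$ is a unit if some $d_i=2$. In kind II the far weights are those of level $r-te_i$ with $1\le t\le d_i$. Let $Z$ be the set of the remaining levels. It contains $0$, since $\lambda$ is isotropic, and
\begin{equation}\label{eq:Z}
\textstyle\sum_i n_iu_i=0\qquad(n\in Z).
\end{equation}
Hence no two elements of $Z$ differ by some $e_i$.

\emph{Kind I.} If $s=0$, we are in the first row. If $s\geq2$, then $e_1+e_2\in Z$ must be the top of the box. So $r=(1,1)$ and $u_1+u_2=0$, which is again the first row. If $s=1$, then $r\le d+1$. The case $r\le d$ gives $(A_n,\omega_1)$ and $(C_n,\omega_1)$. The case $r=d+1$ gives $d+1=0$ in $\Bbbk$, and the other entries of kind I.

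\emph{Kind II, all $d_i=1$.} The near and far levels are those with $|n|=1$ and $|n|=|r|-1$. Hence $|r|\geq3$. Also $|r|\le4$, for otherwise $Z$ would contain all levels with $|n|=2,3$. The self-dual factors are $A_1$ for $r_i=1$; $(D_m,\varepsilon_1)$ for $r_i=2$; $(A_5,\omega_3)$, $(D_6,\omega_6)$, $(E_7,\omega_7)$ for $r_i=3$; and $(A_7,\omega_4)$, $(D_8,\omega_8)$ for $r_i=4$.

If $|r|=3$, then \eqref{eq:Z} reads $\sum r_iu_i=0$. For $r=(1,1,1)$, $(2,1)$, $(3)$, this is solvable in units exactly when, respectively, $0$ is a sum of three units, $2$ is a unit, or $3=0$. If $|r|=4$, then $Z$ consists of the levels with $|n|$ even. Then \eqref{eq:Z} says that $2=0$ and all $u_i$ are equal.

\emph{Kind II, $d_1=2$.} Write $r=(r_1,r')$.
\begin{itemize}
\item Let $|r'|=0$. The near levels $1,2$ must differ from the far levels $r_1-1,r_1-2$, so $r_1\geq5$. If $r_1\geq7$, then $3,4\in Z$. This leaves $B_5$ with $5=0$, and $B_6$ with $3=0$.
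\item Let $|r'|=1$. For $r_1=2$ the level $(0,1)$ is both near and far. For $r_1\geq5$ we have $(3,0),(4,0)\in Z$. For $r_1=3$, \eqref{eq:Z} reads $3u_1+u_2=0$, so $6$ is a unit. For $r_1=4$ it reads $3u_1=u_1+u_2=0$.
\item Let $|r'|\geq2$. Then $Z$ contains every $(a,n')$ with $0<a<r_1$ and $n'\neq0,r'$. This forces $r_1=|r'|=2$. If the second factor were $(C_m,\omega_1)$ with $m\geq2$, the level $(0,2)$ would be both near and far. So the type is $(D_m,\varepsilon_1)\times(C_n,\omega_1)$ with $m,n\geq2$, and \eqref{eq:Z} reads $u_i=-u_1$ for $i>1$.
\end{itemize}

In each case the condition in the table is equivalent to the solvability of \eqref{eq:Z} in units, with $2$ a unit if some $d_i=2$. The solution is unique up to a common factor, except for $r=(1,1,1)$.

Conversely, take such a solution, with $s\geq1$. For a root $\alpha$ in the $i$-th component put $u_\alpha=2u_i$ if $d_i=2$ and $\alpha$ is long, and $u_\alpha=u_i$ otherwise. Define $b$ on $\Z\Phi_0\oplus\Z\lambda$ by
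\[
b(\alpha,x)=u_\alpha\pair{x}{\alpha},\qquad b(\lambda,\lambda)=0 .
\]
In kind I let $X$ be this lattice. In kind II let $X$ be its image in the weight lattice. The kernel is generated by $2\lambda-\sigma$, where $\sigma\in\Z\Phi_0$ has the same image as $2\lambda$. So $b$ descends to $X$, because $b(\lambda,\sigma)=\sum r_iu_i=0$. With $\Phi_1=\pm W\lambda$, Axioms (B2) and (B3) hold since $\lambda$ is minuscule, and (B4) holds by the choice of the $u_i$.

\subsubsection{The non-minuscule case}
Suppose $\pair{\lambda}{\alpha}\geq2$ for some even root $\alpha$. By Lemma \ref{lem:string} (4), $\delta=\lambda-\alpha$ is anisotropic. So $2$ is a unit, and $2\delta$ lies in a component $C_n$ with long roots $\pm2\delta_i$.

\emph{First suppose that $\alpha$ lies in another component $\Psi$.} Then $\lambda=\delta_1+\theta$, with $\theta$ a dominant root of $\Psi$. We count all roots of a simply laced system as short. Then $\theta$ is short. For otherwise $\pair{\theta}{\eta}\geq2$ for some short $\eta$, and $\lambda-\eta$ would be an isotropic root in the interior of a string.

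Put $u=\theta(h)=-\delta_1(h)$, a unit. For a short root $\theta'\neq\pm\theta$ of $\Psi$, the weight $\delta_1+\theta'$ is not far. So $\theta'(h)=u$ unless $\theta-\theta'$ is a root. If $\theta'$ is orthogonal to $\theta$, then $\theta'(h)=0$, and so $\theta-\theta'$ must be a root. This leaves $\Psi=B_m$ ($m\geq1$), $A_2$, $C_3$, $F_4$ and $G_2$.

In the last four cases $-\theta=\theta'+\theta''$, with short roots at an angle $2\pi/3$ to $\theta$. If $n\geq2$, then $\delta_2+\theta'$ is neither near nor far, but its value on $h$ is the unit $\theta'(h)$. Hence $n=1$. For $G_2$, Lemma \ref{lem:first} (4) shows that $6$ is a unit. For $A_2$, $C_3$ and $F_4$ we get $\theta'(h)=\theta''(h)=u$, so $3=0$.

For $A_2$ the simple roots are $-\theta',-\theta''$. In the other cases just one simple root of $\Psi$ is non-orthogonal to $\theta$, and its coefficient in $\theta$ is $1$ or $2$. Thus $u$ determines all values of $h$.

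\emph{Next suppose $\alpha\in C_n$.} Since $3\delta_1$ is not a root, $\lambda$ is $\delta_1+\delta_2+\delta_3$ or $2\delta_1+\delta_2$. Put $u=\delta_1(h)$, a unit. The $\delta_j$ orthogonal to $\lambda$ vanish on $h$.

In the first case $\delta_2(h)=\delta_3(h)=u$, so $3=0$. Also $n\le4$, since $\delta_1+\delta_4+\delta_5$ would be neither near nor far and have value $u$.

In the second case $\delta_2(h)=-2u$. The weight $\delta_1-2\delta_2$ is neither near nor far, so $5=0$. The weight $\delta_1+2\delta_3$ rules out $n\geq3$.

\emph{Conversely}, for each of these types take $X=\Z\Phi_0+\Z\delta_1$ and $\Phi_1=W\lambda\cup\{\pm\delta_i\}$. Let $b$ be induced by the following invariant integral form, for which the $\delta_i$ are pairwise orthogonal. If $\lambda=\delta_1+\theta$, take $(\theta,\theta)=2$ and $(\delta_i,\delta_i)=-2$. Otherwise take $(\delta_i,\delta_i)=1$.

Axioms (B2) and (B3) hold by inspection. So does (B4) for anisotropic $\beta$: the value $b(\lambda,\beta)$ is a unit multiple of $\pair{\lambda}{\beta}$, and exactly one or none of $\lambda\pm\beta$ is a root, according as this integer is non-zero or zero. For $\beta\in W\lambda$ it suffices to check one of $\pm\beta$. The values of $(\lambda,\beta)$ are as follows.
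\begin{itemize}
\item Let $\lambda=\delta_1+\theta$ and $\beta=\delta_1+\theta'$. The value is $0$ for $\beta=\lambda$. It is $-1$ or $-2$ only for near $\beta$, and $-4$ for the far one. The value $-3$ belongs to near $\beta$ for $G_2$, and to $\beta$ neither near nor far for $A_2,C_3,F_4$.
\item Let $\Psi=B_m$ and $\beta=\pm\delta_j+\theta'$ with $j>1$. The value is $2$ for near $\beta$, $-2$ for far $\beta$, and $0$ otherwise.
\item Let $\lambda=\delta_1+\delta_2+\delta_3$. The non-negative values are $1,2$ for near $\beta$, and $0,3$ for $\beta$ neither near nor far.
\item Let $\lambda=2\delta_1+\delta_2$. The non-negative values are $3,4$ for near $\beta$, and $0,5$ for $\beta$ neither near nor far.
\end{itemize}
No $\beta$ is both near and far. So (B4) holds under the conditions in the table, and the proof is complete. \qed

\subsection{Applications}
By Theorems \ref{thm:main} and \ref{thm:list}, the components with odd roots that occur in split basic supergroups over $\Z$ are exactly those of the $\mathrm{GL}(m|n)$. We record two further consequences.

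\begin{corollary}\label{cor:rigid}
Let $\operatorname{Spec}\Bbbk$ be connected, and let $\bG,\tilde\bG$ be basic supergroups with isomorphic fibres at one geometric point. Suppose that the weights of the roots of this fibre generate $X$, and that it has no component of type $A_1\times A_1\times A_1$. Then $\bG$ and $\tilde\bG$ are isomorphic \'etale locally.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} (1), the isomorphism class of the root datum with its set of odd roots is locally constant on the base. So \'etale locally both supergroups are split, with the same root datum and the same odd roots. The roots generate $X$, so Theorem \ref{thm:list} shows that the lines $L_\gamma$ agree. Now apply Theorem \ref{thm:iso}.
\end{proof}

\begin{corollary}\label{cor:lift}
Let $\bG$ be a basic supergroup over a field $K$ of characteristic $p$, whose geometric fibre has a component in one of the last three blocks of the table. Let $\Bbbk$ be an Artinian local ring with residue field $K$. If $\mathcal O(\bG)$ lifts to a flat super-commutative Hopf superalgebra over $\Bbbk$, then $p=0$ in $\Bbbk$.
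\end{corollary}

\begin{proof}
Let $\mathbf O$ be a flat lift. By \cite[Theorem 5.7]{MS2} we have $\mathcal O(\bG)\simeq\mathcal O(\bG_{ev})\otimes\wedge(K^n)$. Lift $\mathcal O(\bG_{ev})$ to a smooth $\Bbbk$-algebra $A$. By smoothness, $A\to\mathcal O(\bG)_0$ lifts to $A\to\mathbf O_0$. Lifting the odd generators too, we get a map $A\otimes\wedge(\Bbbk^n)\to\mathbf O$. It is an isomorphism modulo the nilpotent maximal ideal, and hence an isomorphism by flatness.

So $\mathbf O$ represents a quasi-reductive supergroup, which is basic because its fibre is. It splits over a faithfully flat extension of $\Bbbk$. In that extension $p=0$ by Theorem \ref{thm:list}, and hence $p=0$ in $\Bbbk$.
\end{proof}

\end{document}
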